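\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The attractor of the Ostrovsky--Hunter equation]
{The global attractor of the periodic Ostrovsky--Hunter equation and convergence to the corner wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
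We determine where periodic entropy solutions of the Ostrovsky--Hunter equation go after they break. The global attractor is the set of states whose momentum $\frac13-u_{xx}$ is a nonnegative measure. It attracts all bounded data uniformly, at a rate independent of the data, and each solution approaches a single isospectral subset of it. Large data of generic shape converge to the parabolic corner wave, with error asymptotic to $1/(2t)$. We also show that every periodic entropy solution of the Degasperis--Procesi equation approaches the set of states with momentum of one sign. The main tool is a one-sided estimate obtained by treating the momentum as a tensor density of weight three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The shocks of a periodic solution of the inviscid Burgers equation dissipate all of its oscillation, and the solution decays to its mean. Once a conservative nonlocal term is added this is no longer so. Large waves still break and lose energy, but there are now waves which never break, and one would like to know what is left when the shocks have done their work. In this paper we answer this question for two equations. The first is \emph{the Ostrovsky--Hunter equation}\footnote{It is also called the reduced Ostrovsky or the Vakhnenko equation. Any period and any nonzero coefficient on the right-hand side can be normalized to one.}
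\begin{equation}\tag{OH}\label{OH}
(u_t+uu_x)_x=u,\qquad \mu(u):=\int_0^1u\,dx=0,
\end{equation}
which models long waves in a rotating fluid \cite{Os,Hu}. The second is \emph{the Degasperis--Procesi equation} \cite{DP}
\begin{equation}\tag{DP}\label{DP}
u_t+uu_x+P_x=0,\qquad P-P_{xx}=\tfrac32u^2 .
\end{equation}
In both cases $u(t,x)$ is real-valued and $x\in S^1=\R/\Z$.

Smooth solutions of \eqref{OH} can break in finite time \cite{Hu,LPS}. Grimshaw, Helfrich and Johnson \cite{GHJ} identified the sign of $1-3u_{xx}$ as the deciding quantity, and Preston \cite{Pr} proved that a change of sign forces the breakdown of periodic $C^2$ solutions. A sharp breaking criterion for \eqref{DP} was recently given in \cite{LYY}. Past the breaking time, both equations have unique global entropy solutions, see \cite{CdR,CRR} and \cite{CK1,CK2}. The paper \cite{CK2} also takes up the long-time behavior of periodic solutions of \eqref{DP}.

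Numerical experiments going back to Hunter \cite{Hu} (see also \cite{Bo}) indicate that the shocks of \eqref{OH} weaken and that large waves settle on the \emph{corner wave} $\varphi(x-t/36)$, where
\begin{equation}\label{corner}
\varphi(x)=\tfrac16\big(x-\tfrac12\big)^2-\tfrac1{72},\qquad 0\le x\le1,
\end{equation}
is extended periodically. This is remarkable, since Geyer and Pelinovsky \cite{GP} have shown that the corner wave is linearly unstable. We know of no proof of this behavior, and of no identification of the limiting states of general periodic entropy solutions of either equation.

We will prove that the global attractor of \eqref{OH} is
\begin{equation}\label{attractor}
\cA=\big\{u:\ \mu(u)=0,\ \ u_{xx}\le\tfrac13\ \text{in the sense of distributions}\big\},
\end{equation}
and that every entropy solution satisfies $\dist_{L^\infty}(u(t),\cA)\le Ct^{-1/4}$ for $t\ge1$ with an absolute constant $C$. Each solution approaches a single isospectral subset of $\cA$. For an open dense set of shapes $f$, which contains $\sin2\pi x$, the solution with data $Af$ converges to a translate of the corner wave as soon as $A$ is large. For \eqref{DP} we will prove that every entropy solution approaches the set of states whose momentum has the sign of the mean.

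Our starting point is the work of Lenells, Misio\l ek and T\i\u{g}lay \cite{LMT}, who regard DP and its relative $\mu$DP as transport equations for a tensor density of weight three. Up to a Galilean change of variables, $\mu$DP with nonzero mean is \eqref{OH}.\footnote{A link between DP and the Vakhnenko equation was pointed out by Hone and Wang \cite{HW}.} From \cite{LMT} we take this point of view, a global existence theorem and a Lax pair. A transported density cannot change its sign, so the appearance of positivity in the limit must be the work of the shocks. What we add is a way to measure it. We pair the momentum with test functions attached to two characteristics. For weight three the nonlinear part of the resulting identity is a sum of squares, whatever the sign of the momentum, and this leads to a one-sided estimate in the spirit of Oleinik's.

Section \ref{sec:entropy} collects the facts about entropy solutions that we need. The one-sided estimate is proved in Section \ref{sec:estimate}. In Section \ref{sec:attractor} we identify the attractor of \eqref{OH} and show that the Lax spectrum converges. Section \ref{sec:corner} is devoted to the corner wave and Section \ref{sec:DP} to \eqref{DP}. Two computations are deferred to the appendices.

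We do not determine which isospectral set is selected by data of intermediate size, and we do not claim that the exponent $1/4$ is optimal.

\section{Entropy solutions and the momentum density}\label{sec:entropy}

Both equations can be written as
\begin{equation}\label{balance}
u_t+\big(\tfrac12u^2\big)_x=F ,
\end{equation}
where $F$ is the mean-zero primitive of $u$ for \eqref{OH} and $F=-P_x$ for \eqref{DP}. Put $(\nu,\kappa)=(0,1)$ in the first case and $(\nu,\kappa)=(1,0)$ in the second. Then
\begin{equation}\label{source}
\nu F-F_{xx}=-\big(\tfrac32\nu u^2+\kappa u\big)_x .
\end{equation}
We define the \emph{momentum} by
\[
m=\nu u-u_{xx}+\tfrac\kappa3 .
\]
For smooth solutions $m_t+um_x+3u_xm=0$, which says that $m\,dx^3$ is carried by the flow of $u$. If $u$ solves \eqref{OH}, then $\frac13+u(t,x-t/3)$ solves the $\mu$DP equation of \cite{LMT} and has the same momentum up to translation.

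\subsection{Energy and dissipation}
An \emph{entropy solution} is a function $u$, continuous in time with values in $L^1(S^1)$ and bounded on compact time intervals, such that
\[
f(u)_t+g(u)_x\le f'(u)F
\]
for every convex $f\in C^2$, where $g'(u)=uf'(u)$. The mean $\mu(u)$ is conserved. The dissipation
\[
\cD=uF-\big(\tfrac12u^2\big)_t-\big(\tfrac13u^3\big)_x
\]
is a nonnegative measure. Applying the definition to $\frac M2u^2\pm f$, we obtain for any $f\in C^2$
\begin{equation}\label{defect}
\big|f(u)_t+g(u)_x-f'(u)F\big|\le M\cD,
\end{equation}
where $M$ is a bound for $|f''|$ on an interval containing the range of $u$.

For \eqref{OH} we have $\int uF\,dx=0$. For \eqref{DP} we have $\int uF\,dx=\frac32\frac d{dt}\int u(4-\partial_x^2)^{-1}u\,dx$. Hence the energy
\[
E(u)=\frac12\int_0^1\big(u^2-3\nu\,u(4-\partial_x^2)^{-1}u\big)dx\ \ge\ \frac18\|u\|_{L^2}^2
\]
satisfies
\begin{equation}\label{energy}
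E(u(t_1))-E(u(t_2))=\cD\big([t_1,t_2]\times S^1\big)\ge0 .
\end{equation}
In particular $F$ is bounded uniformly in time.

Every $u_0\in L^\infty(S^1)$, with mean zero in the case of \eqref{OH}, gives rise to a unique entropy solution on $[0,\infty)$; cf.\ \cite{CRR,CK2}. Indeed, $u\mapsto F$ is Lipschitz in $L^1$ on bounded subsets of $L^\infty$, so Kruzhkov's theory \cite{Kr} and a contraction argument give a unique local solution. The bound $\|u(t)\|_\infty\le\|u_0\|_\infty+\int_0^t\|F\|_\infty$ makes it global.

\subsection{Characteristics}
The source $F$ is continuous, and Lipschitz in $x$. Let $\Pi$ be its mean-zero primitive and let $V_0$ be a primitive of $u_0$ on $\R$. By the Lax--Oleinik formula, $u=V_x$ where
\begin{equation}\label{LO}
V(t,x)=\min_{\gamma(t)=x}\Big\{V_0(\gamma(0))+\int_0^t\big(\tfrac12\dot\gamma^2+\Pi(s,\gamma)\big)ds\Big\}.
\end{equation}
The minimizers solve $\ddot\gamma=F(s,\gamma)$. We use the following standard consequences, see \cite{CS,Da}.

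\begin{lemma}\label{lem:char}
\textup{(a)} For $0<\tau\le t$ we have $u_x(t,\cdot)\le\frac1\tau+\frac\tau3\esssup_{[t-\tau,t]\times S^1}F_x$. We may therefore take $u(t,\cdot)$ to be left-continuous for $t>0$.

\textup{(b)} The solution of $\ddot\gamma=F(s,\gamma)$ with $\gamma(t)=x$ and $\dot\gamma(t)=u(t,x)$ is a minimizer in \eqref{LO}. For $0<s<t$ the function $u(s,\cdot)$ is continuous at $\gamma(s)$, with value $\dot\gamma(s)$.
\end{lemma}

Part (a) is obtained by adding to a minimizer a variation that is linear on $[t-\tau,t]$. For (b) one approaches $x$ from the left by points where $V(t,\cdot)$ is differentiable. At an interior point of a minimizer, the semiconcave function $V(s,\cdot)$ is touched from below by a $C^1$ function and is therefore differentiable.

We call the curve in (b) the \emph{backward characteristic} from $(t,x)$. Two of them with different endpoints cannot meet at a positive time, because they would have the same velocity there. Thus the backward characteristics from points $a<b\le a+1$ satisfy $a(s)<b(s)\le a(s)+1$ for $0<s\le t$.

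\section{A one-sided estimate for the momentum}\label{sec:estimate}

In this section we first derive an identity that holds for both equations, and then apply it to \eqref{OH}.

\subsection{Testing the momentum between two characteristics}
Fix a time $t>0$ and points $a<b$. For a smooth function $\chi$ on $[a,b]$ which vanishes at both ends we set
\begin{equation}\label{pairing}
\langle m,\chi\rangle=\int_a^b\Big((\nu\chi-\chi_{xx})u+\tfrac\kappa3\chi\Big)dx+\big[\chi_xu\big]_a^b .
\end{equation}
If $u$ is smooth, this is $\int_a^bm\chi\,dx$. Let $p$ be the function with zero momentum which agrees with $u$ at the endpoints, and let $v$ be the remainder:
\[
\nu p-p_{xx}+\tfrac\kappa3=0,\qquad p(a)=u(a),\quad p(b)=u(b),\qquad v=u-p .
\]
Then
\begin{equation}\label{pairingv}
\langle m,\chi\rangle=\int_a^b(\nu\chi-\chi_{xx})v\,dx .
\end{equation}
Identities of this kind, which contain no derivative of $u$, need only be checked for smooth $u$. The general case follows by approximating $u$ boundedly and almost everywhere by smooth functions with the same values at $a$ and $b$.

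\begin{proposition}\label{prop:identity}
Let $a(t)<b(t)$ be backward characteristics of an entropy solution. Let $\phi(t,x)$ be smooth in $x$ and, together with its $x$-derivatives, $C^1$ in $t$. Assume that $\phi$ vanishes at $x=a(t)$ and at $x=b(t)$. Then
\begin{equation}\label{identity}
\frac d{dt}\langle m,\phi\rangle=\big\langle m,\ \phi_t+p\phi_x-2p_x\phi\big\rangle+\frac12\int_a^b(4\nu\phi_x-\phi_{xxx})\,v^2\,dx .
\end{equation}
\end{proposition}

\begin{proof}
See Appendix \ref{app:identity}.
\end{proof}

The first term is the action of the vector field $p$ on $\phi$, viewed as a density of weight $-2$, which is the weight dual to that of $m$. The second term contains no derivative of $v$. This is special to weight three, and it is the reason why shocks cause no difficulty.

\subsection{The estimate for the Ostrovsky--Hunter equation}
Let $u$ be an entropy solution of \eqref{OH}. For $a<b$ write $\ell=b-a$ and
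\[
\phi_{ab}(x)=\frac{(x-a)^2(b-x)}{\ell},\qquad Y(t,a,b)=\langle m(t),\phi_{ab}\rangle .
\]
Explicitly,
\begin{equation}\label{Yexplicit}
Y=\int_a^b\Big(\frac{6(x-a)}{\ell}-2\Big)u\,dx+\frac{\ell^3}{36}-\ell\,u(b).
\end{equation}

\begin{theorem}\label{thm:estimate}
Every entropy solution of \eqref{OH} satisfies
\[
Y(t,a,b)\ge-\frac4{3t}\qquad\text{for all }t>0\text{ and }a<b\le a+1 .
\]
\end{theorem}

\begin{proof}
Let $N(t)$ be the supremum of $-Y(t,a,b)$ over $a<b\le a+1$. By \eqref{Yexplicit} it is nonnegative and locally bounded up to $t=0$. If $\phi_{ac}$ is extended by zero for $x>c$, then
\[
(b-x)\phi_{ab}(x)=\int_a^b\frac{2(c-a)}{\ell}\,\phi_{ac}(x)\,dc .
\]
The weight on the right is nonnegative and has integral $\ell$. Therefore
\begin{equation}\label{average}
\langle m,(b-x)\phi_{ab}\rangle=\int_a^b\frac{2(c-a)}\ell\,Y(t,a,c)\,dc\ \ge\ -\ell N .
\end{equation}

Now let $a$ and $b$ move along backward characteristics, so that $\dot a=p(a)$ and $\dot b=p(b)$, and take $\phi=\phi_{ab}$. Since $p_{xx}=\frac13$, the divided differences of $p$ have the form $p[x,y]=\frac16(x+y)+\mathrm{const}$. It follows that
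\[
\frac{\phi_t+p\phi_x-2p_x\phi}{\phi}=2p[a,x]+p[x,b]-p[a,b]-2p[x,x]=-\frac{x-a}6 .
\]
As $\phi_{xxx}=-6/\ell$, Proposition \ref{prop:identity} gives
\[
\dot Y=-\frac16\langle m,(x-a)\phi\rangle+\frac3\ell\int_a^bv^2\,dx .
\]
In the first term we write $x-a=\ell-(b-x)$ and use \eqref{average}. For the second, $\int_a^b\phi_{xx}^2\,dx=4\ell$, so \eqref{pairingv} yields $Y^2\le4\ell\int_a^bv^2\,dx$. Since $\ell\le1$ and $Y+N\ge0$, we arrive at
\begin{equation}\label{riccati}
\dot Y\ge-\tfrac16(Y+N)+\tfrac34Y^2 .
\end{equation}

Suppose that $K=\sup_{0<t\le T}tN(t)$ exceeds $4/3$ for some $T$. Along any pair of backward characteristics as above, the function $h=-tY$ satisfies $h\le K$, and by \eqref{riccati}
\[
t\dot h\le h\big(1-\tfrac34h\big)+\tfrac T6(K-h).
\]
Choose $\delta\in(0,K)$ so that the right-hand side is negative for $h\in[K-\delta,K]$. Start from a time $t_1\le T$ and an interval for which $h>K-\delta$. Then $h>K-\delta$ on all of $(0,t_1]$. This is impossible, because $Y$ is bounded and so $h\to0$ as $t\to0$.
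\end{proof}

\section{The attractor of the Ostrovsky--Hunter equation}\label{sec:attractor}

We now turn Theorem \ref{thm:estimate} into a statement about the dynamics. In this section $C$ denotes absolute constants.

\subsection{Uniform attraction}
The set $\cA$ in \eqref{attractor} consists of the mean-zero functions with $m\ge0$. Since $\varphi_{xx}=\frac13-\frac13\delta_0$, it can also be described as
\begin{equation}\label{hull}
\cA=\{\varphi*\varrho:\ \varrho\text{ is a probability measure on }S^1\},\qquad \varrho=3m .
\end{equation}
In other words, $\cA$ is the closed convex hull of the translates of the corner wave. Its elements are uniformly Lipschitz, and it is compact in $L^\infty$.

\begin{theorem}[Global attractor]\label{thm:attractor}
\textup{(a)} If $u_0\in\cA$, then the entropy solution of \eqref{OH} extends to a Lipschitz solution defined for all $t\in\R$, with values in $\cA$.

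\textup{(b)} Every entropy solution of \eqref{OH} satisfies
\[
\dist_{L^\infty}\big(u(t),\cA\big)\le Ct^{-1/4},\qquad t\ge1 .
\]
\end{theorem}

\begin{proof}
(a) It is proved in \cite[Section 5]{LMT} that $\mu$DP data in $H^s$, $s>3$, with nonzero mean and nonnegative momentum give solutions that exist for all $t\in\R$ and whose momentum stays nonnegative. This is our assertion for smooth $u_0\in\cA$. In general we mollify $u_0$. The resulting solutions are uniformly Lipschitz in $(t,x)$, so a subsequence converges to a Lipschitz solution with values in $\cA$. A Lipschitz solution is an entropy solution.

(b) For $\ell=1$, formula \eqref{Yexplicit} reads $Y=6F(b)-u(b)+\frac1{36}$. By Theorem \ref{thm:estimate}, the mean-zero function $F_x-6F=u-6F$ is bounded above by $\frac1{36}+\frac4{3t}$. For $t\ge\frac12$ it is therefore bounded in $L^1$. The periodic Green's function of $\partial_x-6$ is bounded, so $|F|\le C$, and hence $F_x=u\le C$. Lemma \ref{lem:char}(a) now gives
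\begin{equation}\label{oleinik}
u_x\le C,\qquad |u|\le C\qquad\text{for }t\ge1 .
\end{equation}

Let $\ell=t^{-1/4}$, let $\rho(x)=30\ell^{-5}(\ell^2/4-x^2)_+^2$, which has integral one, and put $w=\rho*u(t)$. By \eqref{average} and Theorem \ref{thm:estimate},
\[
\tfrac13-w_{xx}=\rho*m\ge-\frac{30}{\ell^3}\cdot\frac4{3t}=-40\ell .
\]
Hence $w/(1+120\ell)\in\cA$, and in particular $|w|+|w_x|\le C$. The one-sided bound in \eqref{oleinik} implies
\[
w(x+\ell/2)-C\ell\le u(t,x)\le w(x-\ell/2)+C\ell .
\]
Thus $\|u(t)-w\|_\infty\le C\ell$, and (b) follows.
\end{proof}

\begin{corollary}
The entropy solutions of \eqref{OH} that are defined for all $t\in\R$ are exactly the orbits in $\cA$. For $t\ge1$ every entropy solution satisfies
\[
-\tfrac1{72}-Ct^{-1/4}\le u(t,x)\le\tfrac1{36}+Ct^{-1/4},
\]
and the constants $\frac1{72}$ and $\frac1{36}$ cannot be lowered.
\end{corollary}

\begin{proof}
For the first assertion, apply Theorem \ref{thm:attractor}(b) with the initial time tending to $-\infty$. The second follows from \eqref{hull}, because the range of $\varphi$ is $[-\frac1{72},\frac1{36}]$.
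\end{proof}

\subsection{Convergence of the spectrum}
The flow on $\cA$ preserves the spectrum of the Lax operator of \cite{LMT}, that is, of the problem
\begin{equation}\label{lax}
\psi_{xxx}=-\zeta m\psi,\qquad\zeta\in\mathbb C\setminus\{0\}.
\end{equation}
To give this a meaning in the presence of shocks we introduce
\[
\psi_1=\psi,\qquad\psi_2=\psi_x-\zeta u\psi,\qquad\psi_3=\partial_x\psi_2+2\zeta u\psi_x-\tfrac12\zeta^2u^2\psi .
\]
Then \eqref{lax} becomes $\Psi_x=\cU\Psi$ with
\[
\cU(u)=\begin{pmatrix}\zeta u&1&0\\ -\frac32\zeta^2u^2&-2\zeta u&1\\ -\frac13\zeta-\zeta^3u^3&-\frac32\zeta^2u^2&\zeta u\end{pmatrix}.
\]
For $u\in L^\infty(S^1)$ let $\Psi$ be the matrix solution with $\Psi(0)=I$, and let $\Delta_\zeta(u)=\tr\Psi(1)$ be the Floquet discriminant. It is continuous with respect to $L^1$ convergence on bounded subsets of $L^\infty$.

\begin{theorem}\label{thm:spectrum}
For every entropy solution of \eqref{OH} and $1\le t_1<t_2$,
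\begin{equation}\label{variation}
\big|\Delta_\zeta(u(t_2))-\Delta_\zeta(u(t_1))\big|\le C_\zeta\big(E(u(t_1))-E(u(t_2))\big),
\end{equation}
where $C_\zeta$ depends only on $\zeta$. Consequently $\Delta_\zeta(u(t))$ has a limit $\Delta^\infty_\zeta$ as $t\to\infty$, and the $L^\infty$ distance from $u(t)$ to the isospectral set
\[
\{w\in\cA:\ \Delta_\zeta(w)=\Delta_\zeta^\infty\text{ for all }\zeta\}
\]
tends to zero.
\end{theorem}

\begin{proof}
Let $\cQ(u)=\int_0^us\,\cU'(s)\,ds$ and $\cV=\cW-\cQ$, where
\[
\cW=\begin{pmatrix}0&0&-1/\zeta\\ \frac13-\zeta F&0&0\\0&\frac13+\zeta F&0\end{pmatrix}.
\]
Using $F_x=u$ one finds (see Appendix \ref{app:lax})
\begin{equation}\label{algebra}
\cU'(u)F-\cW_x+[\cU,\cV]=0 .
\end{equation}
Therefore
\[
\cU_t-\cV_x+[\cU,\cV]=\cR,\qquad \cR:=\cU(u)_t+\cQ(u)_x-\cU'(u)F .
\]
By \eqref{defect} and \eqref{oleinik}, $|\cR|\le C_\zeta\cD$ for $t\ge1$.

For any smooth periodic matrices $\cU$ and $\cV$ we have
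\[
\frac d{dt}\tr\Psi(1)=\int_0^1\tr\Big(\Psi(1)\Psi^{-1}\big(\cU_t-\cV_x+[\cU,\cV]\big)\Psi\Big)dx .
\]
Indeed, the terms containing $\cV$ are the $x$-derivative of $-\tr(\Psi(1)\Psi^{-1}\cV\Psi)$, which takes the same value at $0$ and at $1$. We apply this formula to mollifications of $\cU$ and $\cV$ in $(t,x)$. For these, the expression in parentheses is the mollification of $\cR$ plus a term that tends to zero in $L^1_{\mathrm{loc}}$. Integrating in time, passing to the limit and using \eqref{energy}, we obtain \eqref{variation}.

The energy is monotone and bounded below, so $\Delta_\zeta(u(t))$ converges. By Theorem \ref{thm:attractor}, every sequence $u(t_n)$ with $t_n\to\infty$ has a subsequence converging uniformly to some $w\in\cA$, and $\Delta_\zeta(w)=\Delta_\zeta^\infty$.
\end{proof}

\section{Convergence to the corner wave}\label{sec:corner}

Small smooth data lie in $\cA$ and keep their energy forever. In this section we show that large data behave very differently. The solution first approaches a sawtooth, as for the Burgers equation, and then follows one of the shock-peakons of \cite{Lu,LMT} down to the corner wave.

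\subsection{Solutions with one shock}
We begin with the transport law for $m$ away from the shocks.

\begin{lemma}\label{lem:transport}
Let $u$ be an entropy solution of \eqref{OH} with $u(t_0)\in W^{2,\infty}(J)$ on an interval $J$. For $y\in J$ let $\eta(t,y)$ solve $\ddot\eta=F(t,\eta)$ with $\eta(t_0)=y$ and $\dot\eta(t_0)=u(t_0,y)$. Assume that $u(t,\eta)=\dot\eta$ and $\eta_y\ge c>0$ on $[t_0,t_1]\times J$. Then $u(t)\in W^{2,\infty}(\eta(t,J))$ and
\[
m(t,\eta(t,y))\,\eta_y(t,y)^3=m(t_0,y)\qquad\text{for almost every }y\in J .
\]
\end{lemma}

\begin{proof}
The functions $\eta$ and $\dot\eta$ are Lipschitz in $y$. Since $F_x=u$, we have $\ddot\eta_y=\dot\eta\,\eta_y$. This is a linear ODE for $\eta_y$ whose coefficient and initial values are Lipschitz in $y$, so $\eta_y$ and $\dot\eta_y$ are Lipschitz too. Now
\[
m(t,\eta)\,\eta_y^3=\tfrac13\eta_y^3-\dot\eta_{yy}\eta_y+\dot\eta_y\eta_{yy},
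\]
and the same ODE shows that the time derivative of the right-hand side vanishes.
\end{proof}

We say that $u$ \emph{has one shock}, at $\gamma$, if $u\in W^{2,\infty}(\gamma,\gamma+1)$ and
\[
\sigma=u(\gamma-)-u(\gamma+)>0 .
\]
In this case we put $\varepsilon=\|m\|_{L^\infty(\gamma,\gamma+1)}$.

The property of having one shock persists for a short time. To see this, extend $u(t_0)$ from $(\gamma,\gamma+1)$ to $\R$ by constants. The method of characteristics gives a Lipschitz solution $\tilde u$ of $\tilde u_t+\tilde u\tilde u_x=F$ on a time interval whose length depends only on the Lipschitz constants of this datum and of $F$. Let $\gamma(t)$ solve $\dot\gamma=\frac12\big(\tilde u(t,\gamma)+\tilde u(t,\gamma+1)\big)$. Then $\sigma=\tilde u(t,\gamma+1)-\tilde u(t,\gamma)$ satisfies $|\dot\sigma|\le\mathrm{const}\,|\sigma|$, so it stays positive. The periodic extension of $\tilde u|_{(\gamma,\gamma+1)}$ is an entropy solution of \eqref{balance} with the given source $F$, and by Kruzhkov's theorem it equals $u$. Characteristics can leave the interval $(\gamma,\gamma+1)$ but cannot enter it, so Lemma \ref{lem:transport} applies.

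\begin{proposition}\label{prop:oneshock}
There is an absolute constant $c_0>0$ with the following property. Suppose that at some time an entropy solution of \eqref{OH} has one shock and
\begin{equation}\label{basin}
\varepsilon\le c_0\,\sigma\min(1,\sigma)^6 .
\end{equation}
Then it has one shock at all later times. Moreover, there are constants $x_*,t_*$ such that, as $t\to\infty$ and uniformly in $0<d<1$,
\begin{equation}\label{asymptotics}
\begin{aligned}
\gamma(t)&=x_*+\frac t{36}+O(e^{-t/8}),\\
u(t,\gamma(t)+d)&=\varphi(d)+\frac{d-\frac12}{t+t_*}+O(e^{-t/8}).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We may assume that \eqref{basin} holds at $t=0$. As long as $u$ has one shock, write
\[
u(t,\gamma+d)=\varphi(d)+\sigma\big(d-\tfrac12\big)+e(t,d),\qquad0<d<1 .
\]
Then $e_{dd}=-m$, $e(0)=e(1)$ and $\int_0^1e=0$. Hence $|e|$, $|e_d|$ and $|e-e(0)|$ are all at most $\varepsilon$. The Rankine--Hugoniot condition and the equation on the two sides of the shock give
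\[
\dot\gamma=\tfrac1{36}+e(0),\qquad\dot\sigma=-\tfrac\sigma2\big(u_x(\gamma+)+u_x(\gamma-)\big).
\]
In particular
\begin{equation}\label{sigma}
|\dot\gamma-\tfrac1{36}|\le\varepsilon,\qquad|\dot\sigma+\sigma^2|\le\varepsilon\sigma .
\end{equation}
Along a characteristic, with $d$ its distance from the shock on its left,
\[
\dot d=\tfrac16d(d-1)+\sigma\big(d-\tfrac12\big)+e-e(0),\qquad u_x=\tfrac13d-\tfrac16+\sigma+e_d .
\]

The momentum is amplified just ahead of the shock, where $u_x<0$ once $\sigma$ is small. We compensate for this with a weight, and set
\[
\theta=\frac{|m|\,(d+3\sigma)^6}{\sigma^7},\qquad\Theta(t)=\esssup_{0<d<1}\theta\ \ge\ \frac{3^6\varepsilon}{\sigma}.
\]
By Lemma \ref{lem:transport}, the logarithmic derivative of $\theta$ along a characteristic is
\[
-3u_x+6\,\frac{\dot d+3\dot\sigma}{d+3\sigma}-7\frac{\dot\sigma}\sigma
\ \le\ -\frac12-\frac{27\sigma^2}{d+3\sigma}+7\sigma+16\varepsilon+\frac{2\varepsilon}\sigma .
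\]
Here we used \eqref{sigma} and the identity
\[
\tfrac16d(d-1)+\sigma\big(d-\tfrac12\big)=\tfrac16(d+3\sigma)(d-1)+\tfrac12\sigma d .
\]

As long as $\Theta\le1$ we have $\varepsilon\le\sigma/729$. The logarithmic derivative is then at most
\[
-\frac14+G(\sigma),\qquad G(\sigma)=8\sigma-\frac{27\sigma^2}{1+3\sigma},
\]
and $\frac12\le\frac d{dt}(1/\sigma)\le2$. We have $G\le0$ for $\sigma\ge\frac83$ and $G\le\frac18$ for $\sigma\le\frac1{64}$. In the remaining range $G$ is bounded, and $\sigma$ stays there for a time at most $128$. Therefore
\begin{equation}\label{Theta}
\Theta(t)\le C_0\,\Theta(0)\,e^{-t/8}
\end{equation}
with an absolute constant $C_0\ge1$.

Condition \eqref{basin} gives $\Theta(0)\le4^6c_0$. We choose $c_0$ so that $4^6c_0C_0\le\frac12$. Then \eqref{Theta} improves the assumption $\Theta\le1$, and it keeps the Lipschitz constant of $u$ between the shocks bounded. By the local persistence noted above, the solution has one shock and satisfies \eqref{Theta} for all $t\ge0$. Finally $\varepsilon\le\sigma e^{-t/8}$, so \eqref{sigma} gives $\frac d{dt}(1/\sigma)=1+O(e^{-t/8})$ and $\dot\gamma=\frac1{36}+O(e^{-t/8})$. This proves \eqref{asymptotics}.
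\end{proof}

\subsection{Large data}
Call a mean-zero function $f\in C^2(S^1)$ \emph{admissible} if its primitive attains its minimum on $S^1$ at a single point $y_*$ and $f'(y_*)>0$. The admissible functions are open and dense among the mean-zero $C^2$ functions.

\begin{theorem}\label{thm:corner}
Every admissible function has a neighborhood $\mathcal O$ in the space of mean-zero $C^2$ functions, and a threshold $A_0$, with the following property. If $f\in\mathcal O$ and $A\ge A_0$, then the entropy solution of \eqref{OH} with $u_0=Af$ satisfies \eqref{asymptotics}. In particular
\[
\lim_{t\to\infty}t\,\big\|u(t,\cdot)-\varphi(\cdot-x_*-t/36)\big\|_{L^\infty}=\tfrac12 .
\]
\end{theorem}

\begin{proof}
Let $\Phi$ be a primitive of $f$. We can choose $\mathcal O$, an interval $J\ni y_*$ of length less than one, and positive constants $k$ and $M$ so that every $f\in\mathcal O$ satisfies
\[
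\|f\|_{C^2}\le M,\qquad f'\ge k\ \text{ on }J,\qquad\Phi\ge\Phi(y_*)+k\ \text{ off }J+\Z .
\]
We will verify \eqref{basin} at the time $t_1=\tau/A$, where first $\tau\ge1/k$ and then $A\ge\tau$ are chosen large. On $[0,t_1]$ we have $|F|,|\Pi|\le\|u\|_{L^2}\le MA$ and $|F_x|=|u|\le2MA$.

Let $y(x)$ be the starting point of the backward characteristic from $(t_1,x)$. In \eqref{LO} we compare this minimizer with a straight line starting at the nearest point of $y_*+\Z$. This gives
\[
\Phi(y(x))\le\Phi(y_*)+\frac1{2\tau}+\frac{2M\tau}A .
\]
For large $A$ we conclude that $y(x)\in J+\Z$ for all $x$. The function $y$ is nondecreasing and $y(x+1)=y(x)+1$. Hence $\{x:y(x)\in J\}$ is an interval whose integer translates partition $\R$. Denote its endpoints by $\gamma$ and $\gamma+1$.

For $y\in J$ let $\eta(t,y)$ solve $\ddot\eta=F(t,\eta)$ with $\eta(0)=y$ and $\dot\eta(0)=Af(y)$. Since $V_0$ is $C^1$, the backward characteristic from $(t_1,x)$ is $\eta(\cdot,y(x))$ whenever $\gamma<x<\gamma+1$. Let $\psi$ be a difference quotient of $\eta$ between two points of $J$, regarded as a function of $s=At$. Then
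\[
|\psi_{ss}|\le\frac{2M}A|\psi|,\qquad\psi(0)=1,\qquad q:=\psi_s(0)\in[k,M].
\]
As $A\to\infty$, the functions $\psi-(1+qs)$ and $\psi_s-q$ tend to zero on $[0,\tau]$, uniformly in the two points and in $f$. For large $A$ we therefore have
\[
\eta_y\ge\tfrac12(1+kAt)\ \text{ on }[0,t_1]\times J,\qquad\frac{\dot\eta_y}{\eta_y}\ge\frac A{4\tau}\ \text{ at }t=t_1 .
\]
On $(\gamma,\gamma+1)$, then, $y(\cdot)$ is the inverse of the bi-Lipschitz map $\eta(t_1,\cdot)$. Its range is an interval, to which Lemma \ref{lem:transport} applies. It follows that $u(t_1)$ has one shock, with
\[
\sigma=\int_\gamma^{\gamma+1}u_x\,dx\ge\frac A{4\tau},\qquad\varepsilon\le\frac{8(M+1)A}{(k\tau)^3}.
\]
Thus $\varepsilon/\sigma\le32(M+1)k^{-3}\tau^{-2}$, which is at most $c_0$ if $\tau$ was chosen large enough. For $A\ge4\tau$ we also have $\sigma\ge1$, and Proposition \ref{prop:oneshock} applies. The last assertion follows from \eqref{asymptotics} because $\varphi$ is Lipschitz.
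\end{proof}

\section{The Degasperis--Procesi equation}\label{sec:DP}

In this final section we carry the argument of Section \ref{sec:estimate} over to \eqref{DP}. For $\mu\ne0$ let $\cA_\mu$ be the set of functions with mean $\mu$ such that $\mu\,(u-u_{xx})$ is a nonnegative measure, and let $\cA_0=\{0\}$.

\begin{theorem}\label{thm:DP}
Let $u$ be the entropy solution of \eqref{DP} with data $u_0\in L^\infty(S^1)$, and let $\mu=\mu(u_0)$. Then
\[
\dist_{L^\infty}\big(u(t),\cA_\mu\big)\to0\qquad\text{as }t\to\infty .
\]
\end{theorem}

The sign of the linear term in \eqref{identity} now depends on the solution. We therefore pass to a limit first and determine this sign afterwards. We will use the fact that \eqref{DP} is invariant under $u(t,x)\mapsto u(-t,-x)$ and under $u(t,x)\mapsto-u(t,-x)$. The second symmetry preserves the entropy condition, so we may assume that $\mu\ge0$.

\subsection{Limit solutions}

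\begin{lemma}\label{lem:limit}
Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)$ converges uniformly to $U(0)$, where $U$ is a bounded, globally Lipschitz solution of \eqref{DP} on $\R\times S^1$ with mean $\mu$.
\end{lemma}

\begin{proof}
The source $F$ is uniformly bounded. The backward characteristics from points $x<x'\le x+1$ remain ordered and within distance one of each other, so their mean velocities over $[t-1,t]$ differ by at most one. Hence the oscillation of $u(t)$ is at most $1+2\sup|F|$ for $t\ge1$, and $u$ is uniformly bounded. The same is then true of $F_x=\frac32u^2-P$. By Lemma \ref{lem:char}(a), $u_x$ is bounded above for $t\ge2$.

It follows that $u$ is bounded in $BV$ and Lipschitz in time with values in $L^1$. A subsequence of $u(t_n+\cdot)$ therefore converges in $C_{\mathrm{loc}}(\R;L^1)$ to a bounded entropy solution $U$. Since $E(u(t))$ has a limit, $E(U(t))$ is constant. By \eqref{energy} and \eqref{defect}, all the entropy inequalities for $U$ are equalities. Thus $U(-t,-x)$ is an entropy solution as well, and Lemma \ref{lem:char}(a) bounds $U_x$ from both sides. The convergence $u(t_n)\to U(0)$ is uniform because the limit is continuous and the $u_x(t_n)$ are uniformly bounded above.
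\end{proof}

The next lemma is a counterpart, for Lipschitz solutions defined for all time, of the pointwise breaking criteria of \cite{Br,LYY}.

\begin{lemma}\label{lem:slope}
The solution $U$ satisfies $|U_x|\le|U|$ almost everywhere, for every $t$.
\end{lemma}

\begin{proof}
By symmetry it is enough to show that $U_x\le|U|$. Suppose that
\[
N=\sup_t\esssup_x\,(U_x-|U|)>0 .
\]
If $U(x)>0$, integration of $U_x\le|U|+N$ gives $|U(x-s)|\ge(|U(x)|+N)e^{-s}-N$ for $s\ge0$. If $U(x)<0$, the same bound holds for $|U(x+s)|$. Since $P\mp P_x=\frac32\int_0^\infty e^{-s}U(x\mp s)^2ds$, we obtain in all cases
\[
P-\sgn(U)P_x\ge\frac{|U|^3}{2(|U|+N)}\ge\tfrac12U^2-\tfrac12N|U| .
\]

Choose a point at which $U_x$ exists and $U_x-|U|>N/2$, and follow the characteristic through it. The difference quotients of $U$ between this characteristic and its neighbors converge to a solution $r$ of $\dot r=-r^2+F_x$. The function $n=r-|U|$ is at most $N$, and for almost every $t$
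\[
\dot n=-r^2+\tfrac32U^2-\big(P-\sgn(U)P_x\big)\le-n^2-2n|U|+\tfrac12N|U| .
\]
Hence $\dot n\le-N^2/4$ whenever $n\ge N/2$. Going backward in time, $n$ must exceed $N$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:DP}}
It suffices to show that $U(0)\in\cA_\mu$ for every $U$ as in Lemma \ref{lem:limit}. By Lemma \ref{lem:slope}, $U(t,\cdot)$ either vanishes identically or has no zeros. This settles the case $\mu=0$. If $\mu>0$, then $U>0$ and $e^{-x}U$ is nonincreasing in $x$.

Write $Z=e^{-x}$, $Z_a=e^{-a}$ and $Z_b=e^{-b}$. For $a<b\le a+1$ we now take
\[
\phi_{ab}(x)=\frac{(Z_a-Z)^2(Z-Z_b)}{Z^2(Z_a-Z_b)},\qquad Y(t,a,b)=\langle m(t),\phi_{ab}\rangle ,
\]
where $m=U-U_{xx}$. Let $N$ be the supremum of $-Y$ over all such intervals and all $t\in\R$. It is finite and nonnegative. As in \eqref{average},
\[
\langle m,(Z-Z_b)\phi_{ab}\rangle=\int_a^b\frac{2(Z_a-Z_c)Z_c}{Z_a-Z_b}\,Y(t,a,c)\,dc\ \ge\ -(Z_a-Z_b)N .
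\]

The interpolating function is $p=\alpha e^x+\beta e^{-x}$, and
\[
\beta\,(Z_a^2-Z_b^2)=Z_aU(a)-Z_bU(b).
\]
The monotonicity of $e^{-x}U$ and the positivity of $U$ show that $0\le\beta(Z_a-Z_b)\le\|U\|_\infty$.

Let $a$ and $b$ move along characteristics and put $\phi=\phi_{ab}$. The flow of $p$ is $\dot Z=-\alpha-\beta Z^2$, and therefore
\[
\frac{\phi_t+p\phi_x-2p_x\phi}\phi=-\beta(Z_a+3Z)+2(p-p_x)=-\beta(Z_a-Z).
\]
With $s=x-a$ and $\ell=b-a\le1$ we also have
\[
4\phi_x-\phi_{xxx}=3\,\frac{(1+2e^{-\ell})e^s-e^{-s}}{1-e^{-\ell}}\ge\frac6{e-1},
\qquad
\phi-\phi_{xx}=\frac{3e^{2s-\ell}-2-e^{-\ell}}{1-e^{-\ell}} .
\]
The last expression is bounded for $0\le s\le\ell\le1$, so \eqref{pairingv} bounds $Y^2$ by a constant multiple of $\int_a^bv^2\,dx$. Writing $Z_a-Z=(Z_a-Z_b)-(Z-Z_b)$ in Proposition \ref{prop:identity}, we obtain
\[
\dot Y\ge-\|U\|_\infty(Y+N)+cY^2
\]
with an absolute constant $c>0$.

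Suppose that $N>0$. Then there is $\delta>0$ such that $\dot Y\ge cN^2/2$ whenever $Y\le-N+\delta$. Starting from an interval with $Y<-N+\delta$ and going backward in time, we reach $Y<-N$, which is impossible. Hence $Y\ge0$. The functions $\phi_{ab}$ with fixed $\ell$ are translates of one another and, once normalized, form an approximate identity as $\ell\to0$. Thus $m\ge0$. \qed

\appendix

\section{Proof of Proposition \ref{prop:identity}}\label{app:identity}

In this appendix primes denote derivatives in $x$. By Lemma \ref{lem:char}(b), the traces of $u$ on the two characteristics are $\dot a$ and $\dot b$. The weak form of \eqref{balance} therefore gives, for any $\chi\in C^1$,
\[
\frac d{dt}\int_a^b\chi u\,dx=\int_a^b\big(\chi_tu+\tfrac12\chi'u^2+\chi F\big)dx+\tfrac12\big[\chi u^2\big]_a^b .
\]
Since $\ddot a=F(t,a)$ and $\ddot b=F(t,b)$, we also have
\[
\frac d{dt}\big[\phi'u\big]_a^b=\big[\phi_t'u+\phi''u^2+\phi'F\big]_a^b .
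\]
We take $\chi=\nu\phi-\phi''$. By \eqref{source}, the terms containing $F$ add up to
\[
\int_a^b(\nu\phi-\phi'')F\,dx+\big[\phi'F\big]_a^b=\int_a^b\phi'\big(\tfrac32\nu u^2+\kappa u\big)dx .
\]
Consequently $\frac d{dt}\langle m,\phi\rangle=B(u)$, where
\begin{align*}
B(u)={}&\int_a^b\Big((\nu\phi_t-\phi_t'')u+\tfrac\kappa3\phi_t+\tfrac12(4\nu\phi'-\phi''')u^2+\kappa\phi'u\Big)dx\\
&+\big[\phi_t'u+\tfrac12\phi''u^2\big]_a^b .
\end{align*}

It remains to show, at a fixed time, that $B(u)$ equals the right-hand side of \eqref{identity}. Neither expression contains a derivative of $u$, so we may assume that $u$ is smooth. Differentiating $\phi(t,a(t))=\phi(t,b(t))=0$, we see that $\phi_t+u\phi'=0$ at both endpoints. For any smooth $w$, integration by parts gives
\begin{equation}\label{parts}
\int_a^b(w\phi'-2w'\phi)(\nu w-w'')\,dx=\frac12\int_a^b(4\nu\phi'-\phi''')w^2\,dx+\big[\tfrac12\phi''w^2-\phi'ww'\big]_a^b .
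\end{equation}
Moreover,
\[
\int_a^b\phi_tm\,dx=\int_a^b\Big((\nu\phi_t-\phi_t'')u+\tfrac\kappa3\phi_t\Big)dx+\big[\phi_t'u-\phi_tu'\big]_a^b,
\]
and $\frac\kappa3\int_a^b(u\phi'-2u'\phi)\,dx=\kappa\int_a^b\phi'u\,dx$. We add these two identities to \eqref{parts} with $w=u$. The boundary terms containing $u'$ cancel, and we find
\[
B(u)=\int_a^b(\phi_t+u\phi'-2u'\phi)\,m\,dx .
\]
Now substitute $u=p+v$ in the first factor. The terms without $v$ give the first term of \eqref{identity}. Since $m=\nu v-v''$ and $v$ vanishes at the endpoints, \eqref{parts} with $w=v$ gives the second. \qed

\section{Proof of the identity \eqref{algebra}}\label{app:lax}

Let $e_{ij}$ denote the matrix units and put
\[
\Lambda=e_{12}+e_{23}-\tfrac\zeta3e_{31},\qquad E_1=\mathrm{diag}(1,-2,1),\qquad E_2=e_{21}+e_{32},\qquad K=e_{32}-e_{21}.
\]
Then $\cW_x=\zeta uK$ and
\begin{align*}
\cU&=\Lambda+\zeta uE_1-\tfrac32\zeta^2u^2E_2-\zeta^3u^3e_{31},\\
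\cV&=\zeta FK-\zeta^{-1}e_{13}+\tfrac13E_2-\tfrac12\zeta u^2E_1+\zeta^2u^3E_2+\tfrac34\zeta^3u^4e_{31}.
\end{align*}
The matrix $e_{31}$ commutes with $E_1$, $E_2$ and $K$, and $e_{13}$ commutes with $E_1$. The remaining commutators are
\begin{gather*}
[\Lambda,K]=-E_1,\qquad[E_1,K]=3E_2,\qquad[E_2,K]=-2e_{31},\\
[E_1,E_2]=3K,\qquad[\Lambda,e_{31}]=-K,\qquad[\Lambda,E_1]=3[E_2,e_{13}]=3(e_{23}-e_{12}),\\
[\Lambda,E_2]=[e_{13},e_{31}]=e_{11}-e_{33},\qquad[\Lambda,e_{13}]=\tfrac\zeta3(e_{11}-e_{33}).
\end{gather*}
The first line gives $[\cU,\zeta FK]=-\cU'(u)F$. In the rest of $[\cU,\cV]$, the other two lines show that the coefficient of $u$ is $\zeta K$ and that the coefficients of all other powers of $u$ vanish. This is \eqref{algebra}. \qed

\end{document}
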